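\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newtheorem*{countthm}{Theorem~\ref{thm:counting}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cl{\textnormal{cl}}
\def\scl{\textnormal{scl}}
\def\rot{\textnormal{rot}}

\begin{document}

\title{Extremal quasimorphisms on free and virtually free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every homologically trivial chain in a finitely generated virtually free group, we give a formula for a quasimorphism which attains the supremum in Bavard duality. Its value on a group element is the value of a finite zero-sum game; this is rational and computable in polynomial time. We also show that in a free group, counting quasimorphisms of length $L$ compute stable commutator length up to an error $O(1/L)$, and that this rate is sharp.
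\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Stable commutator length ($\scl$) is both an infimum over surfaces and a supremum over quasimorphisms. The second description is Bavard duality \cite{Bavard, Calegari_scl}: for a homologically trivial chain $\Gamma$ in a group $G$,
\[
\scl(\Gamma)=\sup_\phi \frac{\phi(\Gamma)}{2D(\phi)},
\]
where $\phi$ runs over the homogeneous quasimorphisms with nonzero defect $D(\phi)$. A surface or quasimorphism which realizes $\scl(\Gamma)$ is called \emph{extremal}.

In a free group the surface side is well understood. Calegari \cite{Calegari_rational} proved that every rational chain has an extremal surface, which can be found by linear programming. Walker \cite{Walker} cut surfaces into rectangles, triangles and further small pieces, and so obtained a polynomial time algorithm for free products of cyclic groups.

Much less is known on the other side. Extremal quasimorphisms exist by a compactness argument, which does not say what they are. Calegari and Walker \cite[\S1.3]{CW} call it a fundamental problem to exhibit one for a given chain, and they note that there is essentially no hyperbolic group in which this can be done for more than a handful of chains. The known constructions each handle a special class. Rotation numbers of hyperbolic structures are extremal for chains which virtually bound immersed surfaces \cite{Calegari_faces, CL}, and their transfers certify an infinite family of other chains \cite{Walker_thesis}. Sums of the counting quasimorphisms of Brooks \cite{Brooks} are extremal for the boundaries of random fatgraphs \cite{CW}. The circle quasimorphisms of \cite{Heuer_gaps, CH_gap} give the lower bound $1/2$, so they are extremal for elements with $\scl=1/2$.

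In this paper we solve the problem for all chains in all finitely generated virtually free groups.

\subsection{Results}\label{sec:results}

Here is the construction in a free group. Write $\Gamma=\sum_i t_ig_i$, where the $g_i$ are cyclically reduced words; allowing zero coefficients, we may assume that they involve every generator. Let $C$ be the disjoint union of the circles $C_i$ spelled by the $g_i$. An oriented edge $\alpha$ of $C$ has an initial vertex $\iota\alpha$, a terminal vertex $\tau\alpha$, and a letter, which is inverted when $\alpha$ is reversed. A \emph{weight} consists of an antisymmetric function $f$ on pairs of vertices of $C$ and an antisymmetric function $\lambda$ on oriented edges of $C$ such that
\begin{align*}
f(\iota\alpha,\iota\beta)+\lambda(\beta)&=\lambda(\alpha)+f(\tau\alpha,\tau\beta) &&\text{if $\alpha$ and $\beta$ have the same letter,}\\
f(p,q)+f(q,r)+f(r,p)&\le 1 &&\text{for all vertices $p,q,r$.}
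\end{align*}
Let $\lambda(C_i)$ be the sum of $\lambda$ around $C_i$, and let $\lambda(\Gamma)=\sum_i t_i\lambda(C_i)$.

Given a cyclically reduced word $g=s_1\cdots s_n$, two players each choose, for every $j$, a random edge of $C$ with letter $s_j$. Call these edges $\alpha_j$ and $\beta_j$. All choices are independent, and the players optimize over their distributions. The \emph{game value} of $g$ is
\begin{equation}\label{eq:free}
\phi(g)=\min_\alpha\max_\beta\sum_{j\in\Z/n\Z}\mathbb E\bigl[f(\iota\alpha_j,\iota\beta_j)+\lambda(\beta_j)+f(\tau\beta_j,\iota\alpha_{j+1})\bigr].
\end{equation}

In Section~\ref{sec:games} we make the same definitions for a virtually free group, using its action on a tree. There $N$ denotes the total translation length of the $g_i$, $|g|$ the translation length of $g$, and $o$ the largest order of a vertex stabilizer. In a free group, $N$ is the total word length and $o=1$.

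\begin{mainthm}
Let $G$ be a finitely generated virtually free group and let $\Gamma\in B_1^H(G)$. Then $4\,\scl(\Gamma)$ is the maximum of $\lambda(\Gamma)$ over all weights, and this maximum is attained at a rational weight. The game value $\phi$ of any maximizing weight is a homogeneous quasimorphism with
\[
D(\phi)\le 2\qquad\text{and}\qquad\phi(\Gamma)=4\,\scl(\Gamma).
\]
The weights form a rational polyhedron with $O(N^2o)$ variables and $O(N^3o^2)$ constraints. For a rational weight, $\phi(g)$ is the optimum of a rational linear program with $O(|g|No)$ variables and constraints.
\end{mainthm}

So $\phi$ is extremal for $\Gamma$ whenever $\scl(\Gamma)\neq0$. For rational $\Gamma$, it can be found and evaluated in polynomial time. In a free product of cyclic groups the time is also polynomial in the number of factors and in the orders of the finite factors.

The two conditions on a weight are modelled on the dual of Walker's linear program, with one condition for rectangles and one for triangles. A dual solution is only a finite table of numbers, and the difficulty is to turn it into a function on the whole group with no loss in the defect. The game does this for a simple reason. The three sides of a triangle in a tree cross each edge twice, in opposite directions. Reversing direction exchanges the players, so one player can copy the other, and everything cancels except a single triangle at the center. The copying strategy is familiar from combinatorial game theory \cite{Conway}. Min-max values of a different kind are used to build quasimorphisms in symplectic topology \cite{EP}.

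It is natural to ask whether counting quasimorphisms could have done the same job. Let $\scl_L(\Gamma)$ be the best lower bound for $\scl(\Gamma)$ given by a linear combination of counting quasimorphisms of words of length at most $L$, and let $|\Gamma|=\sum_i|t_i||g_i|$.

\begin{countthm}
Let $F$ be a free group of finite rank at least $2$.
\begin{enumerate}
\item For all $\Gamma\in B_1^H(F)$ and $L\ge1$, we have $0\le\scl(\Gamma)-\scl_L(\Gamma)\le|\Gamma|/(2L+2)$.
\item There is $w\in[F,F]$ such that $\scl(w)-\scl_L(w)\ge 1/(2L)$ for all $L\ge1$.
\end{enumerate}
\end{countthm}

Thus counting quasimorphisms determine $\scl$, but in general none of them is extremal. Grigorchuk \cite{Grigorchuk} showed that they span a subspace which is dense under pointwise convergence. That does not control the defect, and such control is the content of part (1).

\subsection{Overview of the paper}

Section~\ref{sec:duality} recalls Bavard duality in the form we need. In Section~\ref{sec:games} we define the game and prove that its value is a quasimorphism. Section~\ref{sec:extremal} shows that an optimal weight gives an extremal quasimorphism. Section~\ref{sec:applications} contains an example and the results on counting quasimorphisms.

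\section{Quasimorphisms and duality}\label{sec:duality}

\subsection{Definitions}

A reference for this material is \cite[Chapter~2]{Calegari_scl}. A \emph{quasimorphism} on a group $G$ is a function $\psi:G\to\R$ whose \emph{defect}
\[
D(\psi)=\sup_{g,h}|\psi(g)+\psi(h)-\psi(gh)|
\]
is finite. It is \emph{antisymmetric} if $\psi(g^{-1})=-\psi(g)$, and \emph{homogeneous} if $\psi(g^n)=n\psi(g)$ for all $n\in\Z$. The \emph{homogenization} $\bar\psi(g)=\lim_{n\to\infty}\psi(g^n)/n$ is a homogeneous quasimorphism, and
\[
|\psi-\bar\psi|\le D(\psi),\qquad D(\bar\psi)\le 2D(\psi).
\]
Homogeneous quasimorphisms are conjugation invariant and vanish on torsion.

A \emph{chain} is a finite formal sum $\Gamma=\sum_it_ig_i$ with $t_i\in\R$, and we write $\phi(\Gamma)=\sum_it_i\phi(g_i)$. The chain is \emph{homologically trivial} if every homomorphism $G\to\R$ vanishes on it. Such chains, modulo the relations $g^n=ng$ and $hgh^{-1}=g$, form the space $B_1^H(G)$. For $a\in[G,G]$, let $\cl(a)$ be the least number of commutators with product $a$, and let $\scl(a)=\lim\cl(a^n)/n$. This extends to a seminorm on $B_1^H(G)$, and Bavard duality \cite[Theorem~2.79]{Calegari_scl} can be written as
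\begin{equation}\label{eq:bavard}
4\,\scl(\Gamma)=\sup\{\phi(\Gamma)\mid \phi\text{ homogeneous},\ D(\phi)\le2\}.
\end{equation}

\subsection{Duality before homogenization}

The factor of $2$ lost in homogenization is exactly accounted for by \eqref{eq:bavard}. This is known (compare \cite[Proposition~2.12]{CH_raag}), and we recall the reason.

\begin{lemma}\label{lem:duality}
For $\Gamma\in B_1^H(G)$,
\[
4\,\scl(\Gamma)=\sup\{\bar\psi(\Gamma)\mid\psi\text{ antisymmetric},\ D(\psi)\le1\}.
\]
\end{lemma}
\begin{proof}
The inequality $\ge$ follows from \eqref{eq:bavard}. So both sides are finite seminorms, and they are continuous on the homologically trivial chains with a given finite support. Rational chains are dense among these. After scaling and replacing $tg$ by $g^t$, we may therefore assume $\Gamma=g_1+\dots+g_m$ with $g_1\cdots g_m\in[G,G]$. If $\phi$ is homogeneous and $D(\phi)\le2$, then $|\phi(g_1^n\cdots g_m^n)-n\phi(\Gamma)|\le2(m-1)$. Letting $n\to\infty$, we see that it suffices to treat a single element $a\in[G,G]$.

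For a $1$-boundary $b$ in the real bar complex, let $\|b\|$ be the infimum of the $\ell^1$ norms of the $2$-chains with boundary $b$. Bavard \cite{Bavard} showed that $4\,\scl(a)=\lim\|a^n\|/n$; see also \cite[\S2.5]{Calegari_scl}. By Hahn--Banach there is a linear functional on $1$-boundaries of norm at most $1$ which takes the value $\|a^n\|$ at $a^n$. Any linear extension of it to all chains is a function $\psi$ on $G$ with $D(\psi)\le1$, and $\bar\psi(a)\ge(\|a^n\|-1)/n$. Replacing $\psi(g)$ by $(\psi(g)-\psi(g^{-1}))/2$ preserves $\bar\psi$ and does not increase the defect.
\end{proof}

\section{Games on trees}\label{sec:games}

\subsection{Notation}

Let $G$ be a finitely generated virtually free group, which we may assume is infinite. By \cite{KPS}, it acts without inversions on a locally finite tree $T$, with finite quotient and finite vertex stabilizers. Let $o$ be the largest order of a vertex stabilizer. An element $g$ of infinite order translates an oriented axis by a distance $|g|\ge1$. We take the action to be minimal, so that $T$ is the union of these axes. An oriented edge $e$ of any graph runs from $\iota e$ to $\tau e$, and its reverse is $\bar e$.

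Fix elements $g_1,\dots,g_m$ of infinite order, with axes $A_1,\dots,A_m$, such that the translates of the $A_i$ cover $T$. Put $N=\sum_i|g_i|$. Every $\Gamma\in B_1^H(G)$ has the form $\sum_it_ig_i$ for such a list: discard the torsion elements, and add finitely many elements with coefficient zero.

Let
\[
Y=\coprod_i\,(G\times A_i)\big/\bigl((hg_i,x)\sim(h,g_ix)\bigr).
\]
This is a disjoint union of oriented lines, which we call \emph{strands}. It maps equivariantly to $T$ by $(h,x)\mapsto hx$, and each strand embeds. The group $G$ acts freely on $Y$, and the quotient is a disjoint union of oriented circles $C_i$ of length $|g_i|$.

For a vertex $u$ of $T$, let $P_u$ be the set of vertices of $Y$ over $u$. For an oriented edge $e$ of $T$, let $P_e$ be the set of oriented edges of $Y$ over $e$; these may run along their strands in either direction. All these sets are nonempty. There are $N$ orbits of vertices in $Y$, and each meets $P_u$ at most $o$ times. Hence
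\begin{equation}\label{eq:size}
|P_e|\le|P_{\iota e}|\le No.
\end{equation}

\subsection{Weights}

\begin{definition}
A \emph{weight} is a pair $(f,\lambda)$ of $G$-invariant real functions. The function $f(p,q)$ is defined when $p$ and $q$ lie in the same set $P_u$, and $\lambda$ is defined on the oriented edges of $Y$. We require $f(q,p)=-f(p,q)$ and $\lambda(\bar\alpha)=-\lambda(\alpha)$, as well as the rectangle and triangle conditions
\begin{align}
f(\iota\alpha,\iota\beta)+\lambda(\beta)&=\lambda(\alpha)+f(\tau\alpha,\tau\beta)&&\text{for }\alpha,\beta\in P_e,\tag{R}\\
f(p,q)+f(q,r)+f(r,p)&\le1&&\text{for }p,q,r\in P_u.\tag{T}
\end{align}
\end{definition}

We write $\lambda(C_i)$ for the sum of $\lambda$ over the positively oriented edges of $C_i$, and $\lambda(\Gamma)=\sum_it_i\lambda(C_i)$. We write $\langle\alpha,\beta\rangle$ for the common value of the two sides of (R). Comparing the two expressions gives
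\begin{equation}\label{eq:reverse}
\langle\bar\beta,\bar\alpha\rangle=-\langle\alpha,\beta\rangle.
\end{equation}

Let $\Delta(P)$ be the simplex of probability vectors on a finite set $P$. We extend $\iota$, $\tau$, $\lambda$ and reversal linearly to probability vectors, and we extend $f$ and $\langle\cdot,\cdot\rangle$ bilinearly. Antisymmetry, (R), (T) and \eqref{eq:reverse} remain true, as one sees by taking expectations over independent samples.

\subsection{The game}

Fix a weight. Let $g\in G$ have infinite order, put $n=|g|$, and let $e_j$ $(j\in\Z)$ be the consecutive oriented edges of its axis, so $e_{j+n}=ge_j$. There are two players, Min and Max. For $1\le j\le n$, Min chooses $\alpha_j\in\Delta(P_{e_j})$ and Max chooses $\beta_j\in\Delta(P_{e_j})$. With the convention $\alpha_{n+1}=g\alpha_1$, the \emph{game value} of $g$ is
\begin{equation}\label{eq:game}
\phi(g)=\min_\alpha\max_\beta\sum_{j=1}^n\Bigl(\langle\alpha_j,\beta_j\rangle+f(\tau\beta_j,\iota\alpha_{j+1})\Bigr).
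\end{equation}
If $g$ has finite order, we set $\phi(g)=0$. When $G$ is free and $T$ is its Cayley tree, $P_u$ is identified with the set of vertices of $C=\coprod_i C_i$, and $P_e$ with the set of oriented edges of $C$ having the same letter as $e$. Then \eqref{eq:game} becomes \eqref{eq:free}.

No term in \eqref{eq:game} involves two choices of the same player. So the sum is an affine function of the whole tuple $\alpha$ for fixed $\beta$, and vice versa. Von Neumann's minimax theorem (see \cite{Sion}) says that for such a function on a product of two polytopes, $\min\max=\max\min$.

\begin{proposition}\label{prop:game}
For any weight, the game value $\phi$ is the homogenization of an antisymmetric quasimorphism of defect at most $1$. In particular, $D(\phi)\le2$. Furthermore, $\phi(g_i)=\lambda(C_i)$ for every $i$.
\end{proposition}

For the proof we play the same game on segments. Let $p$ and $q$ be any vertices of $Y$, and let $e_1,\dots,e_n$ be the geodesic in $T$ from the image of $p$ to the image of $q$. For $\alpha_j,\beta_j\in\Delta(P_{e_j})$, define the payoff
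\[
H_{pq}(\alpha,\beta)=\sum_{j=1}^n\langle\alpha_j,\beta_j\rangle+\sum_{j=0}^nf(\tau\beta_j,\iota\alpha_{j+1}),
\]
where $\tau\beta_0$ stands for $p$ and $\iota\alpha_{n+1}$ stands for $q$. There is one term for each edge and one for each vertex of the geodesic; if $n=0$ the payoff is $f(p,q)$. The minimax theorem applies again, and we set
\[
V(p,q)=\min_\alpha\max_\beta H_{pq}(\alpha,\beta)=\max_\beta\min_\alpha H_{pq}(\alpha,\beta).
\]
The function $V$ is $G$-invariant. We need two lemmas. The first bounds the defect, and the second identifies the homogenization.

\begin{lemma}\label{lem:copy}
For all vertices of $Y$, we have $V(q,p)=-V(p,q)$ and
\[
|V(p_1,p_2)+V(p_2,p_3)+V(p_3,p_1)|\le1.
\]
\end{lemma}
\begin{proof}
Given a play $(\alpha,\beta)$ of the game from $p$ to $q$, define a play of the game from $q$ to $p$ as follows: on the edge $\bar e_j$, Min plays $\bar\beta_j$ and Max plays $\bar\alpha_j$. This negates every edge term, by \eqref{eq:reverse}. It also negates every vertex term, since $f(\tau\beta_j,\iota\alpha_{j+1})$ is replaced by $f(\iota\alpha_{j+1},\tau\beta_j)$. Therefore
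\[
V(q,p)=\min_\beta\max_\alpha\bigl(-H_{pq}(\alpha,\beta)\bigr)=-\max_\beta\min_\alpha H_{pq}(\alpha,\beta)=-V(p,q).
\]

Now consider the three games from $p_k$ to $p_{k+1}$, where $k\in\Z/3\Z$. In each game fix an optimal choice for Max. Whatever Min does, the payoff of the $k$th game is then at least $V(p_k,p_{k+1})$.

The images of the $p_k$ span a tripod in $T$, possibly degenerate. Let $u$ be its center. Each oriented edge $e$ of the tripod occurs in exactly one of the three games; let $\beta(e)\in\Delta(P_e)$ be Max's choice there. Let Min play
\[
\alpha(e)=\overline{\beta(\bar e)}.
\]
Along each leg of the tripod, the two games which use that leg are now related by the reversal in the first paragraph. So all the terms cancel in pairs, except for the three vertex terms at $u$.

If the $k$th leg is trivial, let $z_k=p_k$. Otherwise let $d_k$ be the edge of this leg which points into $u$, and let $z_k=\tau\beta(d_k)=\iota\alpha(\bar d_k)$. In both cases $z_k\in\Delta(P_u)$, and the term of the $k$th game at $u$ is $f(z_k,z_{k+1})$. By (T),
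\[
\sum_kV(p_k,p_{k+1})\le f(z_1,z_2)+f(z_2,z_3)+f(z_3,z_1)\le1.
\]
The lower bound follows by reversing the order of the $p_k$.
\end{proof}

\begin{lemma}\label{lem:periodic}
For every $g\in G$ and every vertex $p$ of $Y$, we have $\phi(g)=\lim_{k\to\infty}V(p,g^kp)/k$.
\end{lemma}
\begin{proof}
This is clear if $g$ has finite order, so suppose it does not. For any vertex $q$, cut the quadrilateral $p,g^kp,g^kq,q$ into two triangles. Since $V(g^kp,g^kq)=V(p,q)$, Lemma~\ref{lem:copy} gives $|V(p,g^kp)-V(q,g^kq)|\le2$. So we may assume that $p$ lies over $\iota e_1$, in the notation of \eqref{eq:game}. The game from $p$ to $g^kp$ is then played on $e_1,\dots,e_{kn}$. Let $M=\max|f|$, which is finite because $f$ takes finitely many values.

Let $\beta$ be optimal for Max in \eqref{eq:game}, and extend it to all $j\in\Z$ by $\beta_{j+n}=g\beta_j$. For $x\in\Delta(P_{e_j})$ put
\begin{equation}\label{eq:cj}
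c_j(x)=f(\tau\beta_{j-1},\iota x)+\langle x,\beta_j\rangle.
\end{equation}
The sum in \eqref{eq:game} is $\sum_{j=1}^nc_j(\alpha_j)$, so $\phi(g)=\sum_{j=1}^n\min c_j$. The sequence $\min c_j$ has period $n$. Let Max use $\beta_1,\dots,\beta_{kn}$ in the game from $p$ to $g^kp$. For any choices of Min, the payoff differs from $\sum_{j=1}^{kn}c_j(\alpha_j)$ only at the two ends, and by at most $3M$. Hence $V(p,g^kp)\ge k\phi(g)-3M$.

In the same way, extend an optimal $\alpha$ periodically, and collect the two terms $\langle\alpha_j,\beta_j\rangle+f(\tau\beta_j,\iota\alpha_{j+1})$ which contain each $\beta_j$. This gives $V(p,g^kp)\le k\phi(g)+3M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:game}]
Fix a vertex $p$ of $Y$ and let $\psi(g)=V(p,gp)$. By invariance and Lemma~\ref{lem:copy}, $\psi$ is antisymmetric, and
\[
\psi(g)+\psi(h)-\psi(gh)=V(p,gp)+V(gp,ghp)+V(ghp,p)
\]
has absolute value at most $1$. By Lemma~\ref{lem:periodic}, $\bar\psi=\phi$.

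It remains to evaluate \eqref{eq:game} at $g=g_i$. The strand $\{1\}\times A_i$ is invariant under $g_i$; let $\epsilon_j$ be its edge over $e_j$. If Max plays $\beta_j=\epsilon_j$ for all $j$, then the terms containing $\alpha_j$ add up to
\[
f(\iota\epsilon_j,\iota\alpha_j)+f(\iota\alpha_j,\iota\epsilon_j)+\lambda(\epsilon_j)=\lambda(\epsilon_j).
\]
If Min plays $\alpha_j=\epsilon_j$ for all $j$, then the terms containing $\beta_j$ add up to
\[
\lambda(\epsilon_j)+f(\tau\epsilon_j,\tau\beta_j)+f(\tau\beta_j,\tau\epsilon_j)=\lambda(\epsilon_j).
\]
So either player can force the payoff to be exactly $\lambda(C_i)$.
\end{proof}

\section{Extremal quasimorphisms}\label{sec:extremal}

\subsection{The optimal weight}

We keep the notation of Section~\ref{sec:games}, with $\Gamma=\sum_it_ig_i$.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated virtually free group and let $\Gamma\in B_1^H(G)$. Then $4\,\scl(\Gamma)$ is the maximum of $\lambda(\Gamma)$ over all weights, and this maximum is attained at a rational weight. The game value $\phi$ of any maximizing weight is a homogeneous quasimorphism with
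\[
D(\phi)\le 2\qquad\text{and}\qquad\phi(\Gamma)=4\,\scl(\Gamma).
\]
The weights form a rational polyhedron with $O(N^2o)$ variables and $O(N^3o^2)$ constraints. For a rational weight, $\phi(g)$ is the optimum of a rational linear program with $O(|g|No)$ variables and constraints.
\end{theorem}

Proposition~\ref{prop:game} turns weights into quasimorphisms, which gives one inequality. For the other, we turn quasimorphisms into weights by averaging along the strands.

\begin{lemma}\label{lem:restrict}
Let $\psi$ be an antisymmetric quasimorphism with $D(\psi)\le1$. Then there is a weight with $\lambda(C_i)=\bar\psi(g_i)$ for every $i$.
\end{lemma}
\begin{proof}
Since $G$ acts freely on $Y$, there is an equivariant map $\kappa$ from the vertices of $Y$ to $G$. For \emph{any} two vertices of $Y$, put $E(p,q)=\psi(\kappa(p)^{-1}\kappa(q))$. Then $E$ is invariant and antisymmetric, and $|E(p,q)+E(q,r)+E(r,p)|\le1$ for all $p,q,r$.

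Let $\sigma$ move each vertex one step forward along its strand; it commutes with $G$. If $p$ lies over $C_i$, put $\rho(p)=\bar\psi(g_i)/|g_i|$. On the strand through $p$, the map $\sigma^{|g_i|}$ agrees with a conjugate of $g_i$. It follows that $E(p,\sigma^jp)=j\rho(p)+O(1)$, uniformly in $p$ and $j\ge0$. So the numbers
\[
E_{jk}(p,q)=j\rho(p)+E(\sigma^jp,\sigma^kq)-k\rho(q)\qquad(j,k\ge0)
\]
are within a uniformly bounded distance of $E(p,q)$. Let
\[
f_n=\frac1{n^2}\sum_{j,k=1}^nE_{jk}.
\]
Each $f_n$ is invariant and antisymmetric. It satisfies (T), because
\[
E_{jk}(p,q)+E_{kl}(q,r)+E_{lj}(r,p)\le1
\]
for all $j,k,l$: the terms involving $\rho$ cancel. Also $E_{jk}(p,\sigma q)=E_{j,k+1}(p,q)+\rho(q)$, and so
\[
f_n(p,\sigma q)=f_n(p,q)+\rho(q)+O(1/n).
\]

There are countably many pairs of vertices, so a subsequence of the $f_n$ converges pointwise to a function $f$. Let $\lambda$ be $\rho(q)$ on the edge from $q$ to $\sigma q$, and $-\rho(q)$ on its reverse. Then $f(p,\tau\beta)=f(p,\iota\beta)+\lambda(\beta)$ for every vertex $p$ and oriented edge $\beta$. Together with antisymmetry, this shows that both sides of (R) equal $f(\iota\alpha,\tau\beta)$. So $f$, restricted to pairs over a common vertex, and $\lambda$ form a weight with the required values.
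\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For any weight, Proposition~\ref{prop:game} gives $D(\phi)\le2$ and $\phi(\Gamma)=\lambda(\Gamma)$. So $\lambda(\Gamma)\le4\,\scl(\Gamma)$ by \eqref{eq:bavard}. By Lemmas~\ref{lem:duality} and~\ref{lem:restrict}, the supremum of $\lambda(\Gamma)$ is equal to $4\,\scl(\Gamma)$.

The graph $Y$ has $N$ orbits of vertices and $2N$ orbits of oriented edges. By \eqref{eq:size}, there are at most $N^2o$ orbits of pairs on which $f$ is defined, at most $2N^2o$ orbits of conditions (R), and at most $N^3o^2$ orbits of conditions (T). So the weights form a rational polyhedron of the stated size. A linear function which is bounded above on a nonempty rational polyhedron attains its maximum on a face, and every nonempty face contains a rational point. At any maximizing weight, $\phi(\Gamma)=\lambda(\Gamma)=4\,\scl(\Gamma)$.

Finally, let $g$ have infinite order, and define $c_j$ by \eqref{eq:cj} for variable $\beta$. By the minimax theorem, $\phi(g)$ is the maximum of $y_1+\dots+y_n$ over all $y_j\in\R$ and $\beta_j\in\Delta(P_{e_j})$ which satisfy
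\[
y_j\le c_j(x)\qquad\text{for }1\le j\le n\text{ and }x\in P_{e_j}.
\]
Each $c_j(x)$ is linear in $\beta$, with rational coefficients if the weight is rational. The size of this program is bounded by \eqref{eq:size}.
\end{proof}

\begin{remark}
Rational linear programs can be solved in polynomial time \cite{Schrijver}, which gives the complexity claimed in Section~\ref{sec:results}. For a free product of $k\ge2$ nontrivial cyclic groups, use the graph of groups which has a central vertex with trivial group, a loop for each infinite factor, and a leaf for each finite factor. Then $o$ is the largest order of a finite factor, or $1$ if there is none. The translates of the axis of the product of the generators cover $T$. So we can take $N\le2(\ell+k)$, where $\ell$ is the total length of the words in $\Gamma$.
\end{remark}

\subsection{Interpolation}

Theorem~\ref{thm:main} exhibits $4\,\scl$ as the support function of a rational polyhedron, so it also recovers the fact that $\scl$ is piecewise rational linear \cite{Calegari_rational, Walker}. The polyhedron itself records exactly which values a quasimorphism can take on the $g_i$.

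\begin{corollary}
Let $\phi_0$ be a homogeneous quasimorphism on $G$ with $D(\phi_0)\le2$, and let $S\subset G$ be finite. Then $\phi_0$ agrees on $S$ with the game value of some weight.
\end{corollary}
\begin{proof}
Choose the $g_i$ to include the elements of $S$ of infinite order. The vectors $(\lambda(C_i))_i$ form a polyhedron $Q\subset\R^m$, and we must show that $(\phi_0(g_i))_i\in Q$. If not, a separating hyperplane gives a chain $\Gamma=\sum_it_ig_i$ with $\sup\lambda(\Gamma)<\phi_0(\Gamma)$. By Lemma~\ref{lem:restrict}, $Q$ contains the linear subspace of vectors which come from homomorphisms $G\to\R$. Since the supremum is finite, $\Gamma$ must be homologically trivial. Then Theorem~\ref{thm:main} gives $4\,\scl(\Gamma)<\phi_0(\Gamma)$, contrary to \eqref{eq:bavard}.
\end{proof}

\section{Examples and counting quasimorphisms}\label{sec:applications}

\subsection{An example}

Let $\Gamma=aba^{-1}b^{-1}$ in the free group on $a$ and $b$, and number the vertices of $C$ in order by $\Z/4\Z$. Let $\lambda=1/2$ on each positively oriented edge, and let $f(i+1,i)=1/2$ and $f(i+2,i)=0$. This is a weight with $\lambda(\Gamma)=2$. It is optimal, since $\scl(\Gamma)=1/2$.

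Each letter appears on two oriented edges of $C$, distinguished by the sign of $\lambda$, and $\langle\alpha,\beta\rangle=(\lambda(\alpha)+\lambda(\beta))/2$. So \eqref{eq:free} splits into independent $2\times2$ games, one for each pair $(\beta_j,\alpha_{j+1})$. Draw the word $g$ as a path in $\Z^2$, with $a$ pointing east and $b$ pointing north. For pure choices write $x=\lambda(\beta_j)$ and $y=\lambda(\alpha_{j+1})$. The $j$th payoff is $x+y$ if the path goes straight after the $j$th letter, $\max(x,y)$ if it turns left, and $\min(x,y)$ if it turns right. These games have values $0$, $1/2$ and $-1/2$. Hence $\phi(g)$ is half the signed number of turns in the cyclic word $g$. This is twice the winding number, so we recover the rotation quasimorphism of the once-punctured torus, as in \cite{Calegari_faces}.

\subsection{Relationship to counting quasimorphisms}

From now on $F$ is a free group with a fixed finite basis, acting on its Cayley tree. For a nontrivial reduced word $u$, let $\#_u(g)$ be the number of occurrences of $u$, possibly overlapping, in the reduced word $g$. A \emph{counting quasimorphism of length at most $L$} is the homogenization of a function
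\[
\sum_uc_u\#_u,\qquad c_{u^{-1}}=-c_u,
\]
where $u$ runs over the nontrivial reduced words with at most $L$ letters. Its value on $g$ is obtained by counting occurrences per period along the axis of $g$. Let $4\,\scl_L(\Gamma)$ be the supremum of $\phi(\Gamma)$ over all such $\phi$ with $D(\phi)\le2$. Recall that $|\Gamma|=\sum_i|t_i||g_i|$.

\begin{theorem}\label{thm:counting}
Let $F$ be a free group of finite rank at least $2$.
\begin{enumerate}
\item For all $\Gamma\in B_1^H(F)$ and $L\ge1$, we have $0\le\scl(\Gamma)-\scl_L(\Gamma)\le|\Gamma|/(2L+2)$.
\item There is $w\in[F,F]$ such that $\scl(w)-\scl_L(w)\ge 1/(2L)$ for all $L\ge1$.
\end{enumerate}
\end{theorem}

For the first part we average a quasimorphism over all short subwords. Sums over the pieces of a word also underlie Heuer's decomposable quasimorphisms \cite{Heuer_cup}. The point here is that this particular average does not increase the defect.

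\begin{lemma}\label{lem:average}
Let $\psi$ be antisymmetric with $D(\psi)\le1$, and let $K=L(L+1)/2$. The counting quasimorphism $\phi_L$ of length at most $L$ with coefficients $c_u=\psi(u)/K$ satisfies
\[
D(\phi_L)\le2\qquad\text{and}\qquad|\phi_L(g)-\bar\psi(g)|\le\frac{2|g|}{L+1}.
\]
\end{lemma}
\begin{proof}
For $x,y\in F$, let $x=z_0,\dots,z_d=y$ be the geodesic between them. Put $z_i=x$ for $i<0$ and $z_i=y$ for $i>d$, and define
\[
E(x,y)=\frac1K\sum_{i<j\le i+L}\psi(z_i^{-1}z_j).
\]
The sum is finite since $\psi(1)=0$, and $E$ is invariant and antisymmetric. The function $g\mapsto E(1,g)$ differs from $\sum_u c_u\#_u$ only by bounded end terms, so its homogenization is $\phi_L$.

Take $x_1,x_2,x_3\in F$. Let $x_k(s)$ be the vertex reached by walking $s$ steps from the center of their tripod toward $x_k$, stopping at $x_k$ if we arrive there. In $\sum_kE(x_k,x_{k+1})$, the terms which involve only one leg cancel in pairs. What remains is
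\[
\frac1K\sum_{k}\sum_{\substack{s,t\ge1\\ s+t\le L}}\psi\bigl(x_k(s)^{-1}x_{k+1}(t)\bigr)
=\frac1K\sum_{\substack{s_1,s_2,s_3\ge1\\ s_1+s_2+s_3=L+1}}\ \sum_k\psi\bigl(x_k(s_k)^{-1}x_{k+1}(s_{k+1})\bigr).
\]
On the right, each inner sum has absolute value at most $1$, and there are $L(L-1)/2\le K$ of them. So $g\mapsto E(1,g)$ has defect at most $1$, and $D(\phi_L)\le2$.

Now let $g\ne1$, let $n=|g|$, and let $(z_i)$ be the vertices of the axis of $g$. Put $S_\ell=\sum_{i=1}^n\psi(z_i^{-1}z_{i+\ell})$, so that $\phi_L(g)=K^{-1}\sum_{\ell=1}^LS_\ell$. By periodicity, $|S_{\ell+\ell'}-S_\ell-S_{\ell'}|\le n$, and hence $|S_{nk\ell}/(nk)-S_\ell|\le n$ for all $k\ge1$. But $S_{nk\ell}$ is a sum of $n$ values of $\psi$ on conjugates of $g^{k\ell}$. Letting $k\to\infty$ gives $|S_\ell-\ell\bar\psi(g)|\le n$. Summing over $\ell$, we get $|\phi_L(g)-\bar\psi(g)|\le Ln/K=2n/(L+1)$.
\end{proof}

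\subsection{A word with no extremal counting quasimorphism}

Let $F'$ be the free group on the thirteen letters $v,a_1,\dots,a_4,h_2,\dots,h_9$. The Random Isometry Theorem of Calegari and Walker \cite{CW} implies that for any free group $F$ of finite rank at least $2$, there is an injective homomorphism $F'\to F$ which preserves $\scl$. We use it to regard $F'$ as a subgroup of $F$.

Put $v_i=v$ for odd $i$ and $v_i=v^{-1}$ for even $i$, and put $b=a_1a_2a_3a_4$. Let $\gamma_1,\dots,\gamma_9$ be the elements
\[
v_1a_1,\quad v_2a_2,\quad v_3a_3,\quad v_4a_4,\quad b,\quad a_1^{-2},\quad a_2^{-2},\quad a_3^{-2},\quad a_4^{-2},
\]
and define
\[
\Gamma_0=\gamma_1+\dots+\gamma_9,\qquad w=(h_9\gamma_9h_9^{-1})\cdots(h_2\gamma_2h_2^{-1})\,\gamma_1.
\]
All exponent sums in $w$ vanish, so $w\in[F',F']$. We bound $\scl(w)$ from below using an action on the circle in which $v$ moves four points alternately forward and backward. Then we show that counting quasimorphisms cannot imitate this action.

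\begin{lemma}\label{lem:circle}
We have $\scl(w)\ge15/2$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the group of increasing homeomorphisms of $\R$ which commute with $x\mapsto x+1$. The translation number $\rot$ is a homogeneous quasimorphism on $\mathcal H$ of defect $1$; see \cite[Chapter~2]{Calegari_scl}. Say that $g\in\mathcal H$ \emph{exceeds} an integer $p$ if $g(x)>x+p$ for some $x$. In that case $\rot(g)\ge p$.

If $g$ exceeds $p$ and $g'$ exceeds $p'$, then $hg'h^{-1}g$ exceeds $p+p'+1$ for some $h\in\mathcal H$. Indeed, integer translations are central, so we may assume $p=p'=0$. Choose $x<x'<\min(g(x),x+1)$ and $y<y'<\min(g'(y),y+1)$, and choose $h$ with $h(y)=x'$ and $h(y')=x+1$. Then $hg'h^{-1}g(x)>hg'(y)>x+1$.

Let $s_i=i/4$ and $\delta=1/100$. Send $v$ and the $a_i$ to elements of $\mathcal H$ such that, for $1\le i\le4$,
\[
v_i(s_i-\delta)=s_i+2\delta,\qquad a_i(s_i)=s_i-\delta/2,\qquad a_i(s_i+\delta)=s_i+1-\delta.
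\]
These conditions and their integer translates preserve order, so such elements exist. Then $a_i^{-2}$ exceeds $0$, as we see at $s_i$, and $v_ia_i$ exceeds $1$, as we see at $s_i+\delta$. Since $s_i-\delta>s_{i-1}+\delta$, applying $a_4,a_3,a_2,a_1$ in turn gives
\[
b(s_4+\delta)\ge s_1+4-\delta>(s_4+\delta)+3,
\]
so $b$ exceeds $3$. By the previous paragraph, we can choose the images of $h_2,\dots,h_9$ one at a time so that $w$ exceeds $4+3+8=15$. Bavard duality gives $\scl(w)\ge15/2$ in $F'$, and hence in $F$.
\end{proof}

\begin{lemma}\label{lem:obstruction}
If $\phi$ is a counting quasimorphism on $F$ of length at most $L$ and $D(\phi)\le2$, then $\phi(\Gamma_0)\le14-2/L$.
\end{lemma}
\begin{proof}
Let $\phi$ be the homogenization of $\psi=\sum_u c_u\#_u$, and put $E(x,y)=\psi(x^{-1}y)$. For $g\ne1$, let $g^+$ and $g^-$ be its attracting and repelling fixed points in $\partial F$.

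\emph{Step 1: a cocycle at infinity.} For distinct $\xi_1,\xi_2,\xi_3\in\partial F$, define
\[
\omega(\xi_1,\xi_2,\xi_3)=E(x_1,x_2)+E(x_2,x_3)+E(x_3,x_1),
\]
where $x_k$ is any vertex close enough to $\xi_k$. Occurrences of words inside a leg of the tripod cancel. So $\omega$ depends only on the labels $u_1,u_2,u_3$ of the first $L$ edges of the three legs, read from the center. Explicitly, $\omega=J_{12}+J_{23}+J_{31}$, where $J_{kl}$ is the sum of the coefficients of the subwords of $u_k^{-1}u_l$ which straddle its midpoint. The function $\omega$ is invariant and alternating, and it satisfies the cocycle identity on any four distinct points.

We claim that $|\omega|\le D(\phi)/2\le1$. Choose letters $m_k$ so that the words
\[
y_1=u_1m_1u_1^{-1},\qquad y_2=u_2m_2u_3^{-1},\qquad y_3=u_3m_3u_2^{-1}
\]
are reduced. The $u_k$ begin with distinct letters, so each $y_k^{-1}y_{k+1}$ is cyclically reduced, and
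\begin{align*}
\phi(y_1^{-1}y_2)&=\psi(y_2)-\psi(y_1)+J_{12}+J_{31},\\
\phi(y_2^{-1}y_3)&=\psi(y_3)-\psi(y_2)+2J_{23},\\
\phi(y_3^{-1}y_1)&=\psi(y_1)-\psi(y_3)+J_{31}+J_{12}.
\end{align*}
These add up to $2\omega$. The three elements have product $1$, which proves the claim.

\emph{Step 2: two identities.} Let $g\ne1$ and $\eta\ne g^+$. If $y$ is close enough to $\eta$ and $z$ is close enough to $g^+$, then
\begin{equation}\label{eq:insert}
E(y,gz)=E(y,z)+\phi(g).
\end{equation}
Indeed, the geodesic from $y$ to $z$ follows the axis of $g$ for at least $L$ edges, and replacing $z$ by $gz$ inserts one more period into that part of its label. If $g$ does not fix $\eta$, we can use the vertices $y,gy,gz$ to compute
\[
\omega(\eta,g\eta,g^+)=E(y,gy)-\phi(g).
\]
Put $\xi_i=a_i^+$. Apply the last formula with $\eta=\xi_i$, first to $g=v_i$ and then to $g=v_ia_i$. By \eqref{eq:insert}, $E(y,v_ia_iy)=E(v_i^{-1}y,a_iy)=E(y,v_iy)+\phi(a_i)$. Subtracting gives
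\begin{equation}\label{eq:pants}
\phi(v_ia_i)-\phi(v_i)-\phi(a_i)=\omega(\xi_i,v_i\xi_i,v_i^+)-\omega\bigl(\xi_i,v_i\xi_i,(v_ia_i)^+\bigr).
\end{equation}

Next put $\zeta_4=b^+$ and $\zeta_{i-1}=a_i\zeta_i$. These are fixed points of conjugates of $b$, so they differ from all the $\xi_j$. Take vertices $x_i$ close to $\xi_i$ and $z_4$ close to $\zeta_4$, and put $z_{i-1}=a_iz_i$, so $z_0=bz_4$. We read the subscripts of $\xi$ and $x$ modulo $4$. By \eqref{eq:insert},
\[
E(z_i,x_i)=E(z_{i-1},a_ix_i)=\phi(a_i)-E(x_i,z_{i-1}).
\]
So the sum $\sum_{i=1}^4\bigl(E(x_{i+1},z_i)+E(z_i,x_i)\bigr)$ telescopes to
\[
\sum_i\phi(a_i)+E(x_1,z_4)-E(x_1,bz_4)=\sum_i\phi(a_i)-\phi(b).
\]
Since $\sum_iE(x_i,x_{i+1})=\sum_i\omega(\xi_i,\xi_{i+1},v^+)$, we obtain
\begin{equation}\label{eq:square}
\phi(b)-\sum_{i=1}^4\phi(a_i)=\sum_{i=1}^4\omega(\xi_i,\xi_{i+1},v^+)-\sum_{i=1}^4\omega(\xi_i,\xi_{i+1},\zeta_i).
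\end{equation}

\emph{Step 3: the estimate.} Write the left side of \eqref{eq:pants} as $2-\varepsilon_i$, and the left side of \eqref{eq:square} as $6-\varepsilon_0$. All five numbers $\varepsilon_i$ are nonnegative because $D(\phi)\le2$. Their sum is $14-\phi(\Gamma_0)$ because $\sum_i\phi(v_i)=0$.

For $1\le i\le4$ and $n\ge1$, let $\theta_i(n)=\omega(v_i^{-n}\xi_i,\xi_i,v_i^+)$. By \eqref{eq:pants} and invariance, $\theta_i(1)\ge1-\varepsilon_i$. The cocycle identity gives
\[
\theta_i(n+1)=\theta_i(n)+\theta_i(1)-\omega(v_i^{-n-1}\xi_i,v_i^{-n}\xi_i,\xi_i)\ge\theta_i(n)-\varepsilon_i,
\]
so $\theta_i(n)\ge1-n\varepsilon_i$. The projections of $\xi_i$ and $v_i^{-L}\xi_i$ to the axis of $v$ are at least $L$ edges apart. By Step 1, therefore,
\begin{equation}\label{eq:local}
\omega(v_i^-,\xi_i,v_i^+)=\theta_i(L)\ge1-L\varepsilon_i.
\end{equation}
Now let $i$ be odd, so that $v_i^\pm=v^\pm$ and $v_{i+1}^\pm=v^\mp$. By the cocycle identity and \eqref{eq:local},
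\begin{align*}
\omega(\xi_i,\xi_{i+1},v^+)&=\omega(\xi_i,\xi_{i+1},v^-)-\omega(v^-,\xi_i,v^+)-\omega(v^+,\xi_{i+1},v^-)\\
&\le-1+L(\varepsilon_i+\varepsilon_{i+1}).
\end{align*}
Use this in \eqref{eq:square} for $i=1$ and $i=3$, and bound each of the other six terms by $1$. The result is $6-\varepsilon_0\le4+L(\varepsilon_1+\dots+\varepsilon_4)$. Hence $2\le L\,(14-\phi(\Gamma_0))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counting}]
We have $\scl_L\le\scl$ by \eqref{eq:bavard}. If $\psi$ is antisymmetric with $D(\psi)\le1$, then Lemma~\ref{lem:average} gives $4\,\scl_L(\Gamma)\ge\bar\psi(\Gamma)-2|\Gamma|/(L+1)$. Part (1) now follows from Lemma~\ref{lem:duality}.

The element $w$ is a product of conjugates of the nine terms of $\Gamma_0$. So if $\phi$ is as in Lemma~\ref{lem:obstruction}, then $\phi(w)\le\phi(\Gamma_0)+16\le30-2/L$. Thus $\scl_L(w)\le15/2-1/(2L)$, and part (2) follows from Lemma~\ref{lem:circle}.
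\end{proof}

\begin{remark}
Limits in the defect norm do not help. Suppose that $\phi$ is extremal for $w$, that $D(\phi)=2$, and that $D(\phi-\phi_k)\to0$ for some counting quasimorphisms $\phi_k$. By Step 1, applied to the differences of the $\phi_k$, their cocycles converge uniformly to a continuous cocycle $\omega$ with $|\omega|\le1$. The identities \eqref{eq:pants} and \eqref{eq:square} pass to the limit. Since $\phi(w)\ge30$, every $\varepsilon_i$ is zero, so $\theta_i(n)=1$ for all $n$. By continuity $\omega(v_i^-,\xi_i,v_i^+)=1$, and the rest of Step 3 gives the contradiction $6\le4$.
\end{remark}

\subsection{Extensions}

Theorem~\ref{thm:counting} shows that in general an extremal quasimorphism cannot be computed by looking at subwords of bounded length. The game avoids this restriction because the best choice at one letter can depend on letters arbitrarily far away. A finite state automaton can also carry information over long distances, and we do not know whether every chain in a free group has an extremal quasimorphism computed by one.

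The cancellation in Lemma~\ref{lem:copy} is exact because triangles in a tree are tripods. In a closed surface group, or in a general hyperbolic group, the sides of a triangle are only close to each other, and our construction does not apply as it stands.

\end{document}
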